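# Zero–one law and law of large numbers for diffusions in random environment in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goergen proved that a diffusion in a random environment with finite range of dependence has at most two limiting velocities. He left the directional zero–one law and the law of large numbers open for $d\ge3$. We prove both in every dimension $d\ge2$. We also show that escape in a single direction, with positive probability, forces a deterministic asymptotic direction. The environment may have infinite range of dependence, provided the dependence decays at a sufficiently fast exponential rate. The same results hold for lattice walks with unbounded jumps.

## 1. Introduction

### 1.1 Previous results

For a process $X$ in $\mathbb R^d$ and $l\neq0$, let $A_l=\{l\cdot X_t\to+\infty\}$. Let $P$ denote the annealed law.

Goergen [9] studied diffusions whose coefficients are stationary, bounded, Lipschitz, uniformly elliptic and of finite range of dependence. He proved that $P(A_l\cup A_{-l})\in\{0,1\}$ and that $X_t/t$ converges to a limit taking at most two values. For $d=2$ he proved that $P(A_l)\in\{0,1\}$ and that the limit is deterministic. He stated both as open problems for $d\ge3$. To my knowledge this is still the best general result for diffusions.

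More is known on the lattice. The planar zero–one law for i.i.d. environments is due to Zerner and Merkl [20], and to Slonim [16] for bounded jumps. For $d\ge5$, Berger [2] (i.i.d. case) and Guo [10] (mixing case) showed that there is at most one nonzero velocity. Simenhaus [15] derived an asymptotic direction from transience in an open set of directions. The strongest results are in three 2026 preprints of OpenAI, all for nearest-neighbour walks:

- the zero–one law for $d\ge3$ in strictly elliptic i.i.d. environments [12];
- the zero–one law for $d\ge3$ in uniformly elliptic environments with finite range of dependence [13];
- directional transience implies positive speed in uniformly elliptic i.i.d. environments with $d\ge2$ [14].

A restriction on the dependence is necessary: there are uniformly elliptic, polynomially mixing counterexamples for $d\ge3$ [3].

### 1.2 Results

Throughout, $d\ge2$. We write $|x|$ for the $\ell^1$ norm, $\|x\|$ for the Euclidean norm, and $B(x,k)=\{y\in\mathbb Z^d:|y-x|\le k\}$. A real process *oscillates* if its limsup is $+\infty$ and its liminf is $-\infty$.

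We say that $X$ **satisfies the dichotomy** if one of the following holds, under the annealed law and from any starting point.

**(I)** $X_t/t\to0$ a.s. For every $l\ne0$, the process $l\cdot X_t$ oscillates a.s.

**(II)** There are a deterministic unit vector $u$ and a deterministic $v\ge0$ such that a.s.
$$\|X_t\|\to\infty,\qquad X_t/\|X_t\|\to u,\qquad X_t/t\to vu .$$
For every $l\neq0$ orthogonal to $u$, the process $l\cdot X_t$ oscillates a.s.

In both cases the velocity is deterministic and $P(A_l)\in\{0,1\}$ for every $l$. The set of directions of transience is empty or an open hemisphere.

Let $(\Omega,\mathbb P)$ be a probability space with a measure-preserving action of $\mathbb Z^d$. "Stationary" refers to this action. Let $(\mathcal H_x)_{x\in\mathbb Z^d}$ be σ-fields on $\Omega$, and put $\mathcal H_A=\bigvee_{x\in A}\mathcal H_x$. We assume that, for some integer $R_0$, the σ-fields $\mathcal H_A$ and $\mathcal H_{A'}$ are independent whenever $\operatorname{dist}(A,A')>R_0$.

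Consider the diffusion with generator $\frac12\sum\mathsf a_{ij}(z,\omega)\partial_{ij}+\mathsf b(z,\omega)\cdot\nabla$. Call $(\mathsf a,\mathsf b)$ *$\Lambda$-regular* if it is measurable, stationary and $\Lambda$-Lipschitz in $z$, if $\|\mathsf b\|\le\Lambda$, and if $\mathsf a$ is symmetric with eigenvalues in $[1/\Lambda,\Lambda]$. Write $[z]\in\mathbb Z^d$ for the coordinatewise integer part of $z$.

**(L$_\gamma$)** There are $C_0<\infty$ and $\Lambda$-regular pairs $(\mathsf a^k,\mathsf b^k)$, $k\ge1$, such that $(\mathsf a^k,\mathsf b^k)(z,\cdot)$ is $\mathcal H_{B([z],k)}$-measurable and $\|\mathsf a-\mathsf a^k\|+\|\mathsf b-\mathsf b^k\|\le C_0e^{-\gamma k}$ everywhere.

**Theorem 1.** *There is $\gamma_0=\gamma_0(d,\Lambda)$ such that every diffusion with $\Lambda$-regular coefficients satisfying (L$_{\gamma_0}$) satisfies the dichotomy. In particular, the dichotomy holds under the hypotheses of [9] in every dimension $d\ge2$.*

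The second sentence follows from the first: take $(\mathsf a^k,\mathsf b^k)=(\mathsf a,\mathsf b)$, and let $\mathcal H_x$ be generated by the coefficients on $x+[0,1)^d$. An example with infinite range of dependence is $\mathsf a=\mathrm{Id}$, $\mathsf b(z)=\sum_{x\in\mathbb Z^d}\xi_xe^{-\|z-x\|^2}$, where the $\xi_x$ are arbitrary bounded i.i.d. vectors.

Theorem 1 follows from a theorem on Markov chains. Let $(\Sigma,\nu)$ be a standard Borel probability space of *internal states*. Let $Z_t$, $t\in\mathbb N$, be a chain on $\mathbb Z^d\times\Sigma$ with a measurable stationary transition density $p_\omega(z,z')$ with respect to (counting measure)$\,\otimes\,\nu$. Let $X_t$ be its $\mathbb Z^d$ component. Writing $z=(x,s)$ and $z'=(x',s')$, assume that for some $\kappa>0$ and $C_0<\infty$:

**(C1)** $p_\omega(z,z')\ge\kappa$ if $|x-x'|=1$.

**(C2)** $p_\omega(z,z')\le C_0\kappa^{5|x-x'|}$.

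**(C3)** For each $k\ge1$ there is a stationary function $p^k$ with $|p-p^k|\le C_0\kappa^{5k}$ such that, for each $x$, the map $(\omega,s,z')\mapsto p^k_\omega((x,s),z')$ is $\mathcal H_{B(x,k)}\otimes$Borel measurable.

**Theorem 2.** *Under (C1)–(C3), $X$ satisfies the dichotomy.*

**What is new.**

1. Theorem 1 solves both open problems of [9].
2. When $\Sigma$ is a point, Theorem 2 contains the theorem of [13]. It extends that theorem to non-nearest-neighbour jumps, including unbounded ones, and to infinite range of dependence. It also adds the law of large numbers.
3. To my knowledge, an asymptotic direction had been derived from transience in one direction only for i.i.d. nearest-neighbour walks [14]. For diffusions this conclusion is new even when $d=2$.

We do not prove that $v>0$ in (II), and we require uniform ellipticity. So the main theorems of [12] and [14] are not contained in ours.

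### 1.3 Method and credit

Three ideas come from the OpenAI preprints: continuing a path from a tilted half-space to bound the regeneration radius [12, 14], telescoping displacement entropies [12, 13], and summing the running maxima of endpoint posteriors [12, 13]. We also use regeneration [18], forced steps [5], two opposed walks [20], and the decomposition of a kernel into kernels of random range [11, 4]. Section 6 reproves the zero-speed statement of [19, 9] in our setting.

There are two main new ingredients.

- Lemma 2 shows that a step which merely *depends* on a set is, up to a constant, no more likely than a visit to that set. This handles infinite range and unbounded jumps.
- Lemma 6 bounds the probability that two opposed paths meet in terms of a mutual information and a backtracking probability. It gives a contradiction at one well-chosen scale, in place of the two multiscale contact counts of [12, 13].

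No result of [12–14] is used. Apart from textbook probability, the only input is the heat kernel estimate (7.1).

## 2. Steps of random range

In Sections 2–6 we work in the setting of Theorem 2. Constants $c,C>0$ depend only on the model and on the direction considered, and may change from line to line. Note that $\kappa\le1/(2d)$.

Let $P_z^\omega$ be the quenched law from the state $z$. For a site $x$ put $P_x^\omega=\int P^\omega_{(x,s)}\nu(ds)$, and let $P=\mathbb EP_0^\omega$. It suffices to prove Theorem 2 under $P$. Indeed, by stationarity each conclusion then holds $P^\omega_x$-a.s. for all $x$ and a.e. $\omega$, and from any starting state $Z_1$ has a density.

**Lemma 1.** *There is a deterministic probability vector $(\lambda_k)_{k\ge0}$ with $\lambda_0=2d\kappa$ and $\lambda_k\le C\kappa^{4k}$ such that the transition kernel from $\{x\}\times\Sigma$ equals $\sum_k\lambda_kQ_{x,k}$. Here the $Q_{x,k}$ are stationary random Markov kernels such that:*

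*(a) $Q_{x,0}$ moves to a uniformly chosen neighbour of $x$, with an independent internal state of law $\nu$;*

*(b) for $k\ge1$, $Q_{x,k}$ moves to a site of $B(x,k)$;*

*(c) if $A\cap A'=\emptyset$, then $\{Q_{x,k}:B(x,k)\subset A\}$ and $\{Q_{x,k}:B(x,k)\subset A'\}$ are independent.*

*Proof.* Put $r^k=0$ for $k\le R_0$, and otherwise
$$r^k=\big(p^{k-R_0}-C_0\kappa^{5(k-R_0)}\big)^+\,1\{|x-x'|\le k\}.$$
Then $r^k\le p$. By (C2) and (C3), there is $C_1\ge1$ such that $r^k(z,\cdot)$ has mass at least $1-C_1\kappa^{4k}$ for all $k$. Let $m_k=\max(2d\kappa,1-C_1\kappa^{4k})$.

Set $q^0=\kappa1\{|x-x'|=1\}$. Inductively, let $q^k(z,\cdot)$ be the convex combination of $q^{k-1}(z,\cdot)$ and $(q^{k-1}\vee r^k)(z,\cdot)$ that has mass $m_k$. Then $q^{k-1}\le q^k\le p$ and $m_k\to1$, so $q^k(z,\cdot)\uparrow p(z,\cdot)$ a.e.

Put $\lambda_k=m_k-m_{k-1}$, with $m_{-1}=0$ and $q^{-1}=0$. Let $Q_{x,k}$ have density $(q^k-q^{k-1})/\lambda_k$, ignoring the indices with $\lambda_k=0$. This gives (a) and (b). The kernel $Q_{x,k}$ is deterministic if $k\le R_0$, and is $\mathcal H_{B(x,k-R_0)}$-measurable otherwise. This gives (c). ∎

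We now run the chain by drawing i.i.d. *ranges* $k_t$ of law $\lambda$ and moving with $Q_{X_t,k_t}$. Put $B_t=B(X_t,k_t)$. A step with $k_t=0$ is *forced*. Given $\omega$ and the past, each of the $2d$ forced steps has probability $\kappa$.

A *word* is a finite sequence $\beta=(x_0,k_0,x_1,\dots,k_{n-1},x_n)$ of sites and ranges compatible with (a) and (b). Its *footprint* is
$$F(\beta)=\bigcup_{t<n}B(x_t,k_t).$$
The footprint contains $x_0,\dots,x_{n-1}$. If $n\geq1$ and $x_n\notin F(\beta)$, the last step is forced.

Let $X_{[0,t]}$ be the word formed by the first $t$ steps, and let $\mathcal F_t=\sigma(X_{[0,t]})$. This σ-field reveals neither $k_t$, nor $\omega$, nor the internal states. Define
$$W_\omega(\beta)=P^\omega_{x_0}(X_{[0,n]}=\beta),\qquad W(\beta)=\mathbb EW_\omega(\beta),$$
and extend these weights additively to sets of words. The weight $W$ is translation invariant. By Lemma 1(c),
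$$F(\beta)\cap F(\beta')=\emptyset\ \Longrightarrow\ \mathbb E[W_\omega(\beta)W_\omega(\beta')]=W(\beta)W(\beta').\tag{2.1}$$
If in addition $\beta'$ starts where $\beta$ ends, then $W(\beta\beta')=W(\beta)W(\beta')$. Indeed, if both words are nonempty, the last step of $\beta$ is forced and resets the internal state.

For nonempty $A\subset\mathbb Z^d$, let $\rho_A=\inf\{t:B_t\cap A\ne\emptyset\}$. From each site choose a shortest nearest-neighbour path to $A$. If $F(\beta)\cap A=\emptyset$, let $u(\beta)$ be the distance from the endpoint of $\beta$ to $A$. Let $\beta^A$ be $\beta$ followed by $u(\beta)$ forced steps along the chosen path.

The word $\beta^A$ ends in $A$ and its footprint misses $A$. Hence no such word is a proper prefix of another.

**Lemma 2.** *Fix $\omega$, a starting site and any initial internal law, and compute $W_\omega$ with this initial law. Let $\mathcal B$ be a set of words from that site whose footprints miss $A$. Write $\rho=\rho_A$. Then for all $k\ge0$,*
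$$P^\omega(\rho<\infty,\ X_{[0,\rho]}\in\mathcal B,\ k_\rho=k)\le C\kappa^{3k}\,W_\omega\{\beta^A:\beta\in\mathcal B,\ u(\beta)\le k\}\le C\kappa^{3k}.$$

*Proof.* The left side equals $\lambda_k\sum_{u=0}^kW_\omega\{\beta\in\mathcal B:u(\beta)=u\}$. For fixed $u$, the map $\beta\mapsto\beta^A$ is injective and multiplies weights by $\kappa^u$. Also $\lambda_k\sum_{u\le k}\kappa^{-u}\le C\kappa^{3k}$. Finally, a prefix-free set of words has weight at most 1. ∎

## 3. Regeneration

Fix $l$ with $\max_i|l_i|=1$, and call $h(x)=l\cdot x$ the *height*. Then $|h(x)|\le|x|$, and some unit lattice vector $e$ has $h(e)=1$. Put
$$D=\{B_t\subset\{h\ge0\}\text{ for all }t\}.$$

A word from $0$ to $x$ is *fresh* if its footprint lies in $\{h<h(x)\}$. It is a *bridge* if its footprint lies in $\{0\le h<h(x)\}$. A time $t$ is a *cut* of a word or path if $B_i\subset\{h<h(X_t)\}$ for $i<t$ and $B_i\subset\{h\ge h(X_t)\}$ for $i\ge t$.

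A *piece* is a nonempty bridge with no cut other than its two ends. Concatenations of translated bridges are bridges. Splitting at the cuts writes each bridge uniquely as a concatenation of pieces, and $W$ is multiplicative over this decomposition.

If $\beta$ is fresh and $E\subset D$, then
$$P(\text{the path begins with }\beta,\text{ and its translated remainder lies in }E)=W(\beta)P(E).\tag{3.1}$$
Indeed, $\beta$ is empty or ends with a forced step. The two quenched factors use kernels whose balls lie in complementary half-spaces, so they are independent.

**Lemma 3.** *(a) Almost surely, $\sup_t h(X_t)<\infty$ implies $A_{-l}$, and $\inf_t h(X_t)>-\infty$ implies $A_l$.*

*Suppose now that $P(A_l)>0$.*

*(b) $P(D)>0$. Under $\widehat P=P(\cdot\mid D)$, the path is a concatenation of i.i.d. pieces with law $W$. The height gain $L>0$ of a piece has finite mean.*

*(c) On $\{\sup_th(X_t)=\infty\}$ the path a.s. has a cut. Moreover $P(A_l\cup A_{-l})=1$.*

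*Proof.* (a) Let $K,M\in\mathbb N$. Whenever $h(X_t)\ge-K$, forced steps give $P(\sup_i h(X_i)>M\mid\mathcal F_t)\ge\kappa^{K+M+1}$. If this happens infinitely often, Lévy's zero–one law gives $\sup_i h(X_i)>M$ a.s. This proves the first claim. The second is symmetric.

(b) Choose $M\in\mathbb N$ with $P(\inf_t h(X_t)\ge-M)>0$, and let $A=\{h\le-M-K\}$. On that event, $\rho_A<\infty$ requires $k_{\rho_A}\ge K$, which has probability at most $C\kappa^{3K}$ by Lemma 2. So for large $K$, with positive probability all $B_t$ miss $A$. Starting with $M+K$ forced steps $e$ and using stationarity gives $P(D)>0$.

Next take $A=\{h\ge j\}$ for an integer $j\ge1$, with shortest paths in direction $e$. On $D$ we have $\rho_A<\infty$ a.s. by (a), and $(X_{[0,\rho_A]})^A$ is a bridge with final height in $[j,j+1)$. Summing Lemma 2 over $k$ gives
$$W\{\text{bridges with final height in }[j,j+1)\}\ge cP(D).\tag{3.2}$$

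By (3.1), under $\widehat P$ a given piece $\alpha$ is the word up to the first positive cut with probability $W(\alpha)$. Given this, the remainder has law $\widehat P$. So the total weight $q$ of all pieces is at most 1. The total weight of all bridges is $\sum_nq^n$, which is infinite by (3.2). Hence $q=1$, and the pieces are i.i.d.

By (3.2), the renewal function of $L$ grows at least linearly. The elementary renewal theorem gives $\widehat EL<\infty$.

(c) Let $\rho_j=\rho_{\{h\ge j\}}$. On $\{\sup_t h(X_t)=\infty\}$ these times are finite and tend to infinity. If $k_{\rho_j}\le K$, then at most $K$ forced steps extend $X_{[0,\rho_j]}$ to a fresh word. By (3.1), we then have $P(\text{a cut exists}\mid\mathcal F_t)\ge\kappa^KP(D)$ at $t=\rho_j$.

By Lévy's law, a cut exists a.s. if this happens for infinitely many $j$. By Lemma 2 and Fatou's lemma, the rest of $\{\sup_t h(X_t)=\infty\}$ has probability at most $C\kappa^{3K}$. Let $K\to\infty$.

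There are countably many fresh words. So by (3.1), every $\widehat P$-a.s. property holds a.s. for the remainder of the path after any cut. In particular $\sup_t h(X_t)=\infty$ implies $A_l$ a.s. Together with (a), this proves (c). ∎

Under $\widehat P$, let $S_n$ be the position after $n$ pieces. Then $\mathsf G(A)=\sum_{n\geq0}\widehat P(S_n\in A)$ is the total weight of the bridges ending in $A$.

The *radius* of a piece $\alpha$ is $R=1+\max\{|x|:x\in F(\alpha)\}$. It also bounds the norm of the endpoint. Write $R_i$ for the radius of the $i$th piece.

## 4. The radius has finite mean

**Proposition 4.** *If $P(A_l)>0$, then $\widehat ER<\infty$. Consequently there are a deterministic unit vector $u_l$ with $l\cdot u_l>0$ and a deterministic $v_l\ge0$ such that, a.s. on $A_l$,*
$$\|X_t\|\to\infty,\qquad X_t/\|X_t\|\to u_l,\qquad X_t/t\to v_lu_l.$$

*Proof.* Put $m=\widehat EL$ and $b=\max(2,16/m)$. Fix $N\ge60b$. For $r\ge1$ let
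$$\mu=\mu(r)=\widehat E[R\wedge r]\ge1,\qquad w=w(r)=\frac r{N\mu(r)}.$$
The function $w(r)$ is nondecreasing and tends to infinity. We take $r$ so large that $w$ is large. Constants below depend on neither $N$ nor $r$.

Let $\phi$ be one of the $2d$ functions $\pm x_i$, and put $g=h+\phi/(b\mu)$. Then
$$|g(x)-h(x)|\le|x|/(b\mu)\le|x|/2.$$

*Step 1: many bridges stay in $\{g\ge0\}$.* Let $\mathcal E$ be the set of bridges with footprint in $\{g\ge0\}$ whose endpoint $z$ satisfies $w\le h(z)\le13w$ and $0\le g(z)\le13w$. We claim that $W(\mathcal E)\ge cw$.

By the maximal ergodic inequality and the strong law, there is a constant $C_2$ such that, with $\widehat P$-probability at least $1/2$, for all $k\ge0$,
$$\sum_{i\le k}(R_i\wedge r)\le8k\mu,\qquad mk/2-C_2\le h(S_k)\le2mk+C_2.$$
Assume this, and let $4w/m\le n\le5w/m$. Since $8n\mu<r$, the truncation has no effect for $i\le n$.

Let $x$ be the endpoint, or a point of the footprint, of the $k$th piece, where $k\le n$. Then $|x|\le8k\mu$, so $|g(x)-h(x)|\le mk/2$. Also $h(x)\ge m(k-1)/2-C_2$. Hence $g(x)\ge-m/2-C_2$.

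Precede these $n$ pieces by $K=\lceil m+2C_2\rceil$ forced steps $e$. Each raises $g$ by at least $1/2$. For large $w$ the resulting bridge lies in $\mathcal E$. By uniqueness of the decomposition into pieces, summing over $n$ gives $W(\mathcal E)\ge\frac12\kappa^K\lfloor w/m\rfloor$.

*Step 2: travelling far inside a slab is unlikely.* Let $\mathcal S=\{0\le h<w\}$. Let $E_\phi$ be the event that, for some $t$, the set $F(X_{[0,t]})$ lies in $\mathcal S$ and contains a point with $\phi\ge r$. Such a point has $g\ge Nw/b$.

Take $s\in[Nw/(2b),Nw/b]$ and $A=\{g\ge s\}$. As shortest paths to $A$, use straight paths in a lattice direction $e'$ that maximizes $g$. Since $g(e')\ge1/2$, we have $h(e')\ge0$.

Let $\mathcal B_s$ be the set of words $\beta^A$, where $\beta$ starts at $0$, has footprint in $\mathcal S\setminus A$, ends in $\mathcal S$, and has $u(\beta)\le w$. On $E_\phi$, the word $X_{[0,\rho_A]}$ has its footprint and endpoint in $\mathcal S$. Summing Lemma 2 separately over $k\le w$ and $k>w$ gives
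$$P(E_\phi)\le CW(\mathcal B_s)+Ce^{-cw}.$$

A word of $\mathcal B_s$ has footprint in $\{g<s\}$. Its endpoint $x$ satisfies $s\le g(x)<s+2$ and $0\le h(x)\le2w$. Append to it a translated element of $\mathcal E$. The two footprints are disjoint. The result is a bridge, because the appended part gains height at least $w$. Different pairs give different bridges, because $\mathcal B_s$ is prefix-free. Therefore
$$\mathsf G\{h\le15w,\ s\le g<s+14w\}\ge cw\,W(\mathcal B_s).$$

We can choose at least $N/(28b)$ values of $s$ for which these regions are disjoint. In each region, $|x|\ge b\mu(g(x)-h(x))\ge r/2-15br/N\ge r/4$. Hence
$$P(E_\phi)\le\frac C{Nw}\sum_n\widehat P\big(h(S_n)\le15w,\ |S_n|\ge r/4\big)+Ce^{-cw}.$$

For $n>30w/m$, the summand is at most $\widehat P(h(S_n)\le mn/2)\le e^{-cn}$, by Chernoff's bound for nonnegative variables.

For $n\le30w/m$, the event in the summand implies $\sum_{i\le n}(R_i\wedge r)\ge r/4$. This sum has mean at most $r/8$. By Chebyshev's inequality the summand is at most $64n\,J(r)$, where $J(r)=\widehat E[(R\wedge r)^2]/r^2$. Thus
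$$P(E_\phi)\le\frac{Cw}NJ(r)+Ce^{-cw}.\tag{4.1}$$

*Step 3: conclusion.* Suppose that $R_i>3dr$ and $h(S_i)\le w$. The footprint of the $i$th piece has two points more than $2dr$ apart, so one of the events $E_\phi$ occurs.

For $i\le w/(8m)$, Markov's inequality shows that the first $i-1$ pieces have radii at most $3dr$ and total height at most $w/2$ with probability at least $3/4-1/(8mN)\ge1/2$. Summing over the first index $i$ with $R_i>3dr$ gives
$$\widehat P\Big(\bigcup_\phi E_\phi\Big)\ge cw\,\widehat P(R>3dr,\ L\le w/2).$$
Since $\widehat P\le CP$, (4.1) yields, for all large $r$,
$$\widehat P(R>3dr)\le\frac{C_3}NJ(r)+\psi(w(r)),\qquad\psi(w)=\widehat P(L>w/2)+Ce^{-cw}.$$
The function $\psi$ is nonincreasing and integrable.

Integrate over $r\in[r_0,r_1]$. We have $\int_0^{r_1}J\le2\mu(r_1)$, and $w(r)\ge w(r_0)\vee\frac r{N\mu(r_1)}$ on this interval. Therefore
$$\frac{\mu(r_1)-\mu(3dr_0)}{3d}\le\mu(r_1)\Big[\frac{2C_3}N+N\int_0^\infty\psi\big(t\vee w(r_0)\big)\,dt\Big].$$
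Choose $N$, and then $r_0$, so that the bracket is at most $1/(6d)$. Then $\mu(r_1)\le2\mu(3dr_0)$ for all $r_1\ge r_0$. So $\widehat ER<\infty$.

It follows that $S_n/n\to\widehat ES_1$ and $R_n/n\to0$ a.s., where $l\cdot\widehat ES_1=m>0$. Let $n(t)$ be the number of pieces completed by time $t$. Then $X_t/n(t)\to\widehat ES_1$. Also $n(t)/t$ tends to the reciprocal of the mean duration of a piece, which is $0$ if that mean is infinite. Lemma 3(c) and (3.1) transfer these limits to $A_l$. ∎

## 5. Opposite directions cannot coexist

In this section $h(x)=x_1$. Define
$$T_a=\inf\{t:h(X_t)\ge a\},\qquad U=\inf\{t:h(X_t)<0\},\qquad\Delta(a,b)=P(T_a<U<T_b).$$
For integers $1\le a<b$, $\Delta(a,b)$ is the probability that $U<\infty$ and the maximal height before $U$ lies in $[a,b)$.

### 5.1 Quenched estimates

Fix $\omega$ and $b\geq1$. For a state $z$ put $f(z)=P_z^\omega(U<T_b)$. For a site $x$ put $f(x)=\int f(x,s)\nu(ds)$.

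**Lemma 5.** *The following hold with $C$ independent of $\omega$ and $b$.*

*(i) If $h(x)<b$, then $f(x',s')\le C\kappa^{-|x-x'|}f(x,s)$ for all $x',s,s'$.*

*(ii) If $G\subset\{h<b\}$, then $P_y^\omega(\rho_G<U<T_b)\le C\sup_Gf$ for every site $y$.*

*(iii) If $0<\theta<1$ and $A=\{x:f(x)>\theta\}$, then $P_z^\omega(\rho_A<U\wedge T_b)\le Cf(z)/\theta$ for every state $z$.*

*Proof.* (i) If $h(x')<b$, there is a forced path from $x$ to $x'$ that stays below height $b$ and has length between $1$ and $|x-x'|+2$. Hence
$$f(x,s)\ge\kappa^{|x-x'|+2}f(x').$$
This inequality is trivial if $h(x')\ge b$.

If $0\le h(x')<b$, the Markov property and (C2) give $f(x',s')\le\sum_yC_0\kappa^{5|y|}f(x'+y)$. Otherwise $f(x',s')=f(x')$. Combining these bounds proves (i).

(ii) Let $\rho=\rho_G$. The site $X_{\rho+1}$ is within distance $2k_\rho+1$ of $G$. By the Markov property at time $\rho+1$ and (i), the probability is at most
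$$C\sup_Gf\cdot E^\omega_y[\kappa^{-2k_\rho};\ \rho<\infty].$$
The expectation is bounded, by Lemma 2.

(iii) Let $\mathcal B$ be the set of words from $z$ whose sites lie in $\{0\le h<b\}$ and whose footprints miss $A$. By Lemma 2, the probability is at most $CW_\omega\{\beta^A:\beta\in\mathcal B\}$.

We have $A\subset\{h<b\}$, and $h$ is monotone along shortest paths. So the sites of each $\beta^A$ stay below height $b$. Given that the path begins with $\beta^A$, the event $\{U<T_b\}$ has probability at least $c\theta$, by (i). These words form a prefix-free set. Hence $c\theta\,W_\omega\{\beta^A:\beta\in\mathcal B\}\le f(z)$. ∎

### 5.2 The contact inequality

Assume, for a contradiction, that $P(A_{e_1})>0$ and $P(A_{-e_1})>0$. Let $\widehat P_+$ and $\widehat P_-$ be the conditioned laws for these two directions. Both are at most $CP$. Under $\mathbb Q$, let $X$ and $Y$ be independent paths with laws $\widehat P_+$ and $\widehat P_-$.

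Fix $n\ge1$. Let $V=S_{2n}$ be the position of $X$ after $2n$ pieces. Let $\eta$ be the word traced by $V+Y$ until its height first becomes negative. Its footprint contains $V$ and lies in $\{h\le h(V)\}$. The *first contact time* is
$$\sigma=\inf\{t:B_t\cap F(\eta)\ne\emptyset\},$$
where the $B_t$ are the balls of $X$. Since $V\in F(\eta)$, contact occurs no later than the end of the $2n$th piece. In particular $\sigma<\infty$, and up to time $\sigma$ the heights of $X$ lie in $[0,h(V)]$.

Let $H$ denote Shannon entropy under $\widehat P_+$. Gibbs' inequality, with reference weights proportional to $(1+|x|)^{-d-1}$, and Proposition 4 give
$$H(S_n)\le C+(d+1)\log(1+n\widehat E_+R)\le C\log(n+1).\tag{5.1}$$
Put $\Phi(x)=x(1+\log(1/x))$ and $\Phi(0)=0$. This function is continuous and increasing on $[0,1]$.

**Lemma 6.** *Let $1\le a<b$ be integers, and let $T=T_n$ or $T=\infty$. Let $I$ be the mutual information between $V$ and $\mathcal F_T$ under $\widehat P_+$. Then*
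$$\mathbb Q\big(T_a\le\sigma<T,\ h(V)<b\big)\le C\sqrt{(1+I)\,\Phi(\Delta(a,b))}.$$

*Proof. Step 1: posteriors.* Let $\mathcal G_t$ be generated by $\mathcal F_t$ and $k_t$. Define
$$\pi_t(y)=\widehat P_+(V=y\mid\mathcal G_t),\qquad M_t=\sum_y\max_{i\le t}\pi_i(y).$$
We regard $\pi_t(y)$ as a deterministic function $\pi(y\mid\beta,k)$ of $(\beta,k)=(X_{[0,t]},k_t)$, equal to $0$ on pairs of $\widehat P_+$-probability zero. Thus $\pi_t$ and $M_t$ are defined on every path, and they do not involve $\omega$.

Doob's $L\log L$ inequality gives, for a random variable $\xi\ge0$ of mean 1,
$$E\sup_tE[\xi\mid\mathcal G_t]\le\tfrac e{e-1}\big(1+E\,\xi\log^+\xi\big)\le3+2E\,\xi\log\xi .$$
For each $y$ in the support of $V$, apply this under $\widehat P_+$ to $\xi=\widehat P_+(V=y\mid\mathcal F_T)/\widehat P_+(V=y)$. Since $\mathcal G_t\subset\mathcal F_{t+1}$, on $\{t<T\}$ we have $\widehat E_+[\xi\mid\mathcal G_t]=\pi_t(y)/\widehat P_+(V=y)$. Multiplying by $\widehat P_+(V=y)$ and summing over $y$ gives
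$$\widehat E_+\sup_{t<T}M_t\le3+2I.$$
Hence, for every $K>0$,
$$\mathbb Q(\sigma<T,\ M_\sigma>K)\le(3+2I)/K.\tag{5.2}$$

*Step 2: passing to a common environment.* We now bound
$$\Pi=\mathbb Q\big(T_a\le\sigma,\ h(V)<b,\ M_\sigma\le K\big).$$
For $0\le h(y)<b$, let $\Gamma_y$ be the set of words from $y$ that have footprint in $\{h<b\}$ and end at their first visit to $\{h<0\}$. For $\eta\in\Gamma_y$, let $\mathcal C(\eta)$ be the set of pairs $(\beta,k)$, with $\beta$ a word from $0$, such that:

- $F(\beta)$ misses $F(\eta)$, but the ball of radius $k$ about the endpoint of $\beta$ meets $F(\eta)$;
- the sites of $\beta$ lie in $\{0\le h<b\}$, and one of them has height at least $a$;
- the value of $M$ at $(\beta,k)$ is at most $K$.

Decompose according to the values of $V$, $\eta$ and $(X_{[0,\sigma]},k_\sigma)$. Since $X$ and $Y$ are independent and $\widehat P_\pm\le CP$,
$$\Pi\le C\sum_y\sum_{\eta\in\Gamma_y}\sum_{(\beta,k)\in\mathcal C(\eta)}W(\beta)\,\lambda_k\,\pi(y\mid\beta,k)\,W(\eta).$$
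By (2.1) we may replace $W(\beta)W(\eta)$ by $\mathbb E[W_\omega(\beta)W_\omega(\eta)]$. The factor $W_\omega(\beta)\lambda_k$ is the $P_0^\omega$-probability that the path begins with $(\beta,k)$.

For a path of law $P_0^\omega$, define
$$G=\{h<b\}\cap\bigcup_{T_a\le t<U\wedge T_b}B_t,\qquad q(y)=\sup\{\pi_t(y):M_t\le K\},$$
with $\sup\emptyset=0$. Since $M_t$ is nondecreasing, $\sum_yq(y)\le K$ on every path. No martingale property under $P_0^\omega$ is needed for this.

For fixed $\eta$, a path begins with at most one pair $(\beta,k)\in\mathcal C(\eta)$. If it does, then $G$ meets $F(\eta)$ and $\pi(y\mid\beta,k)\le q(y)$. Hence
$$\Pi\le C\,\mathbb EE_0^\omega\Big[\sum_yq(y)\,W_\omega\{\eta\in\Gamma_y:F(\eta)\cap G\ne\emptyset\}\Big].$$
With $\omega$ and $G$ held fixed, the last weight is at most $P_y^\omega(\rho_G<U<T_b)$. Lemma 5(ii) bounds this uniformly in $y$, so
$$\Pi\le CK\,\mathbb EE_0^\omega\big[\sup\nolimits_Gf\big].\tag{5.3}$$

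*Step 3: a weak-type bound.* Let $0<\theta<1$. The Markov property at $T_a$ and Lemma 5(iii) give
$$P_0^\omega\big(\sup\nolimits_Gf>\theta\big)\le\frac C\theta E_0^\omega\big[f(Z_{T_a});\,T_a<U\wedge T_b\big]=\frac C\theta P_0^\omega(T_a<U<T_b).$$
Average over $\omega$, and write $\Delta=\Delta(a,b)$. The expectation in (5.3) is at most
$$C\int_0^1\min(1,\Delta/\theta)\,d\theta=C\Phi(\Delta).$$
With (5.2), the probability in the lemma is at most $(3+2I)/K+CK\Phi(\Delta)$. Optimize over $K$. ∎

### 5.3 Contact does not occur near the origin

**Lemma 7.** *For each fixed integer $s\geq1$, $\mathbb Q(\sigma<T_s)\to0$ as $n\to\infty$.*

*Proof.* The set $F(X_{[0,T_s]})$ is a.s. finite and does not depend on $n$. Also $V$ is independent of $Y$, and $h(V)\ge2n$. So it suffices to show that $\widehat P_-(x\in F(Y))\to0$ uniformly as $h(x)\to-\infty$, where $F(Y)$ is the footprint of the whole path.

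Let $\mathsf G$ and $R$ refer to the direction $-e_1$. Each level of $h$ has $\mathsf G$-mass at most 1. Hence, for every $r$,
$$\widehat P_-(x\in F(Y))\le\sum_z\mathsf G(z)\widehat P_-(R\ge|x-z|)\le\sum_{|z-x|\le r}\mathsf G(z)+\widehat E_-[2R+1;\,R>r].$$
The last term is small for large $r$, by Proposition 4. It remains to show that $\mathsf G(z)\to0$ uniformly as $h(z)\to-\infty$.

Call two pieces *special*: the forced step $-e_1$, and the forced step $e_2$ followed by the forced step $-e_1$. They have weights $\kappa$ and $\kappa^2$ and the same height gain. Condition on the sequence of pieces, without revealing which special piece is used at each special index. All the heights $h(S_k)$ are then known, and at most one $k$ has $h(S_k)=h(z)$.

For this $k$, the coordinate $e_2\cdot S_k$ is a constant plus a binomial variable with parameters $N_z$ and $\kappa/(1+\kappa)$. Here $N_z$ is the number of special pieces that start above height $h(z)$. Thus $\mathsf G(z)\le C\widehat E_-[(1+N_z)^{-1/2}]$. The variable $N_z$ depends on $z$ only through $h(z)$, and it tends to infinity a.s. ∎

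### 5.4 The contradiction

**Proposition 8.** *$P(A_{e_1})\,P(A_{-e_1})=0$.*

*Proof.* Suppose not, and keep the notation of Section 5.2. Fix an integer $\ell>2\widehat E_+L$. For $n=2^j$ put
$$I_j=H(S_{2n})-H(S_n),\qquad\varepsilon_j=\Delta(n,\ell n).$$
The number $I_j\ge0$ is the mutual information between $V$ and the first $n$ pieces. These pieces determine $X_{[0,T_n]}$, because $h(S_n)\ge n$. So in Lemma 6 we have $I\le I_j$ when $T=T_n$. When $T=\infty$ we have $I=H(V)\le Cj$, by (5.1).

Telescoping and (5.1) give $\sum_{j\le2J}I_j\le C_4J$. So at least half of the integers $j\in(J,2J]$ satisfy $I_j\le2C_4$. Call such $j$ *good*. The sum of $1/(j\log j)$ over good $j$ therefore diverges.

On the other hand $\sum_j\varepsilon_j<\infty$, because each height lies in a bounded number of the intervals $[2^j,\ell2^j)$. Hence there is a sequence of good $j\to\infty$ along which $\varepsilon_j\,j\log j\to0$. Along this sequence, $j\,\Phi(\varepsilon_j)\to0$.

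Fix $s\geq1$ and put $\delta_s=P(T_s<U<\infty)$. Apply Lemma 6 with $b=\ell n$, first with $(a,T)=(s,T_n)$ and then with $(a,T)=(n,\infty)$. Since $\sigma<\infty$ a.s.,
$$1\le\mathbb Q(h(V)\ge\ell n)+\mathbb Q(\sigma<T_s)+C\sqrt{(1+2C_4)\Phi(\delta_s)}+C\sqrt{j\,\Phi(\varepsilon_j)}.$$
Let $j\to\infty$ along the chosen sequence. The first term vanishes by the law of large numbers, the second by Lemma 7, and the fourth by the choice of the sequence.

So $1\le C\sqrt{\Phi(\delta_s)}$ for all $s$. But $\delta_s\to0$ as $s\to\infty$, which is a contradiction. ∎

## 6. Zero speed, and the proof of Theorem 2

**Proposition 9.** *Let $h(x)=x_1$. If $P(A_{e_1})=0$, then $\limsup_th(X_t)/t\le0$ a.s.*

*Proof.* Let $\bar h_t$ be the maximal height of $F(X_{[0,t]})$, with $\bar h_0=-1$. Then
$$\bar h_{t+1}=\max(\bar h_t,\ h(X_t)+k_t),\qquad h(X_t)\le\bar h_t+1.$$
In particular $\bar h_{t+1}-\bar h_t\le k_t+1$.

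For $K\in\mathbb N$ put $\chi_t=1\{\bar h_{t+1}>\bar h_t,\ k_t\le K\}$. For $n,m\ge1$, let $E_{n,m}$ be the event that $k_{n-1}=0$ and $B_i\subset\{h\ge h(X_0)+K\}$ for $n\le i<n+m$.

If $\chi_t=1$, then $\bar h_t<h(X_t)+K$. On the latter event, which is $\mathcal F_t$-measurable, the conditional probability given $\mathcal F_t$ that the path shifted by $t$ lies in $E_{n,m}$ is at most
$$\delta_{n,m}=\inf_{r\in\mathbb N}\Big[P\Big(\sum_{i<n}(k_i+1)>r\Big)+\#B(0,r)\cdot P\big(h(X_i)\ge-r\text{ for all }i<m\big)\Big].$$
To see this, sum over the positions at time $t+n$ that are within distance $r$ of $X_t$, and bound the quenched probability of reaching each by 1. The forced step resets the internal state. The footprint of the next $m$ steps misses $F(X_{[0,t]})$, so (2.1) applies.

By Lemma 3(a), $\inf_t h(X_t)=-\infty$ a.s., so $\delta_{n,m}\to0$ as $m\to\infty$. Apply the strong law for bounded martingale differences along residue classes modulo $n+m$. Almost surely, for all $K,n,m$,
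$$\limsup_N\frac1N\#\{t<N:\chi_t=1\text{ and the path shifted by }t\text{ lies in }E_{n,m}\}\le\delta_{n,m}.\tag{6.1}$$

Fix a path that satisfies (6.1). Assume also that it satisfies the strong law for all finite patterns in $(k_t)$ and for all the sequences $(k_t+1)1\{k_t>K\}$. Suppose that $h(X_N)\ge\delta N$ for some $\delta>0$ and infinitely many $N$. Choose $K$ with $E[k_0+1;\,k_0>K]<\delta/2$. Then $N^{-1}\sum_{t<N}\chi_t$ is bounded away from zero for large such $N$.

Consider the empirical measures of the first $N$ shifts of the sequence $(k_t,X_{t+1}-X_t,\chi_t)_{t\geq0}$. They are tight, because $|X_{t+1}-X_t|\le k_t+1$. Let $\mathbb M$ be a limit point along these $N$. It is stationary, and:

- the $k_t$ are i.i.d. with law $\lambda$, and the increments of $X$ are integrable;
- $\mathbb M(\chi_0=1)>0$, and $\mathbb M(\chi_0=1,E_{n,m})\le\delta_{n,m}$;
- $\chi_0=\chi_t=1$ implies $h(X_t)-h(X_0)\ge\chi_1+\dots+\chi_t-K$, since this holds for every shift of the path.

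By Birkhoff's theorem, $\mathbb M$-a.s. on $\{\chi_0=1\}$ the times with $\chi_t=1$ have positive density. Hence $(h(X_t)-h(X_0))/t$ has a positive limit there. Also $k_t/t\to0$, and $k_t=0$ infinitely often. So $\bigcap_mE_{n,m}$ occurs for some $n$. Thus
$$\mathbb M(\chi_0=1)\le\sum_n\inf_m\delta_{n,m}=0,$$
a contradiction. ∎

**Proof of Theorem 2.** The hypotheses are invariant under signed permutations of the coordinates. So Propositions 8 and 9 hold for every unit lattice vector in place of $e_1$.

If $P(A_l)=0$ for all $l\ne0$, then Lemma 3(a) and Proposition 9 give (I).

Otherwise choose $l$ with $P(A_l)>0$, and a unit lattice vector $e$ with $e\cdot u_l>0$. By Proposition 4, $P(A_e)>0$. Proposition 8 gives $P(A_{-e})=0$, and then Lemma 3(c) gives $P(A_e)=1$. Proposition 4, applied to $e$, gives the three limits in (II) with $u=u_e$ and $v=v_e$.

If $P(A_{l'})>0$, then $u_{l'}=u$, and so $l'\cdot u>0$. Hence $P(A_{l'})=P(A_{-l'})=0$ whenever $l'\perp u$. Lemma 3(a) gives the oscillation. ∎

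## 7. Proof of Theorem 1

Since $\mathsf a$ is Lipschitz, the generator can be written as $\frac12\nabla\cdot(\mathsf a\nabla)+\tilde{\mathsf b}\cdot\nabla$ with $\tilde{\mathsf b}$ bounded and measurable. We use the Aronson–Nash estimates for such operators [1, 17]. They state that the time-one transition law has a jointly continuous density satisfying
$$C^{-1}e^{-C\|z-z'\|^2}\le p(z,z')\le Ce^{-\|z-z'\|^2/C},\qquad|p(z,z')-p(z,z'')|\le C\|z'-z''\|^\theta,\tag{7.1}$$
where $C$ and $\theta\in(0,1]$ depend only on $d$ and $\Lambda$.

Identify $\mathbb R^d$ with $\mathbb Z^d\times[0,1)^d$, let $\nu$ be Lebesgue measure, and observe the diffusion at integer times. By (7.1), condition (C1) holds with $\kappa=\kappa(d,\Lambda)$, and (C2) holds for this $\kappa$.

**Verification of (C3).** Assume (L$_\gamma$). Fix $x\in\mathbb Z^d$ and $k\ge1$. Let $\mathrm{pr}$ be the nearest-point projection onto the closed Euclidean ball of radius $k$ about $x$. The coefficients $\mathsf a^k\circ\mathrm{pr}$ and $\mathsf b^k\circ\mathrm{pr}$ obey the same bounds with constant $\Lambda$, and they are $\mathcal H_{B(x,3dk)}$-measurable. Their time-one density $\tilde p$ is therefore $\mathcal H_{B(x,3dk)}$-measurable and satisfies (7.1).

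Start the original diffusion $X$ and the modified diffusion $\tilde X$ at $z\in x+[0,1)^d$, and drive them by the same Brownian motion. The square root is Lipschitz on uniformly elliptic matrices. So Itô's isometry, Gronwall's lemma and the exponential martingale inequality give
$$E\|X_1-\tilde X_1\|^2\le Ce^{-2\gamma k}+C\,P_z^\omega\Big(\sup_{t\le1}\|X_t-x\|>k\Big)\le C'e^{-2\gamma k},$$
uniformly in $\omega$, $x$, $z$ and $k$.

Test both laws against a probability density that is supported within distance $\delta$ of $z'$ and has Lipschitz constant $C\delta^{-d-1}$. By (7.1),
$$|p(z,z')-\tilde p(z,z')|\le C\delta^\theta+C\delta^{-d-1}e^{-\gamma k}.$$
The choice $\delta=e^{-\gamma k/(d+2)}$ bounds the right side by $Ce^{-\theta\gamma k/(d+2)}$.

For $z$ in the cell of $x$, define $p^j(z,\cdot)=\tilde p(z,\cdot)$ with $k=\lfloor j/(3d)\rfloor$, and put $p^j=0$ for $j<3d$. These functions are stationary. They satisfy (C3), with a larger $C_0$, as soon as
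$$\gamma\ge\gamma_0:=15\,d(d+2)\,\theta^{-1}\log(1/\kappa).$$
By Theorem 2, $(X_n)_{n\in\mathbb N}$ satisfies the dichotomy.

**Passage to continuous time.** Oscillation passes to continuous time trivially. The variables $\sup_{n\le t\le n+1}\|X_t-X_n\|$ have uniformly Gaussian tails, so they are a.s. $o(n)$. This gives the limit of $X_t/t$.

It remains to treat the direction in case (II). Choose $C$ so that, from any point and in any environment, the diffusion stays within distance $C$ of its starting point for one unit of time with probability at least $1/2$.

Let $A$ be a closed set. Apply the conditional Borel–Cantelli lemma at successive visits to $A$ that are at least one time unit apart. It shows that, almost surely, if $X_t\in A$ for arbitrarily large $t$, then $\operatorname{dist}(X_n,A)\le C$ for infinitely many integers $n$.

For $j\ge1$ take
$$A=\{\|z\|\le j\}\cup\big\{z\neq0:\ \big\|z/\|z\|-u\big\|\ge1/j\big\}.$$
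In case (II), $\operatorname{dist}(X_n,A)\to\infty$ a.s. So $X_t\notin A$ for all large $t$. Since $j$ is arbitrary, $\|X_t\|\to\infty$ and $X_t/\|X_t\|\to u$ a.s. ∎

## References

The textbook results used above can be found in [6–8].

1. D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968), 607–694.
2. N. Berger, Limiting velocity of high-dimensional random walk in random environment, *Ann. Probab.* 36 (2008), 728–738.
3. M. Bramson, O. Zeitouni, M. Zerner, Shortest spanning trees and a counterexample for random walks in random environments, *Ann. Probab.* 34 (2006), 821–856.
4. F. Comets, R. Fernández, P. Ferrari, Processes with long memory: regenerative construction and perfect simulation, *Ann. Appl. Probab.* 12 (2002), 921–943.
5. F. Comets, O. Zeitouni, A law of large numbers for random walks in random mixing environments, *Ann. Probab.* 32 (2004), 880–914.
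6. T. Cover, J. Thomas, *Elements of Information Theory*, Wiley.
7. R. Durrett, *Probability: Theory and Examples*, Cambridge University Press.
8. I. Karatzas, S. Shreve, *Brownian Motion and Stochastic Calculus*, Springer.
9. L. Goergen, Limit velocity and zero–one laws for diffusions in random environment, *Ann. Appl. Probab.* 16 (2006), 1086–1123.
10. X. Guo, On the limiting velocity of random walks in mixing random environment, arXiv:1106.5442.
11. S. Kalikow, Random Markov processes and uniform martingales, *Israel J. Math.* 71 (1990), 33–54.
12. OpenAI, A directional zero–one law under strict ellipticity, preprint, 23 September 2026, github.com/openai/math.
13. OpenAI, A directional zero–one law for finite-range-dependent random environments, preprint, 5 October 2026, github.com/openai/math.
14. OpenAI, Directional transience implies ballisticity, preprint, 23 September 2026, github.com/openai/math.
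15. F. Simenhaus, Asymptotic direction for random walks in random environments, arXiv:math/0512388.
16. D. Slonim, Directional transience of random walks in random environments with bounded jumps, *ALEA* 21 (2024).
17. D. W. Stroock, Diffusion semigroups corresponding to uniformly elliptic divergence form operators, *Séminaire de Probabilités XXII*, Lecture Notes in Math. 1321 (1988), 316–347.
18. A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999), 1851–1869.
19. M. Zerner, A non-ballistic law of large numbers for random walks in i.i.d. random environment, *Electron. Commun. Probab.* 7 (2002).
20. M. Zerner, F. Merkl, A zero–one law for planar random walks in random environment, *Ann. Probab.* 29 (2001), 1716–1732.
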